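\documentclass{article}
\usepackage{amsmath,amsthm,amssymb,amsfonts}
\usepackage{enumerate}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem*{them}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\theoremstyle{definition}
\newtheorem{ex}[thm]{Example}
\newtheorem{convention}[thm]{Convention}
\newtheorem{defn}[thm]{Definition}

\newcommand{\msf}{\mathsf}
\newcommand{\bb}{\mathbb}
\newcommand{\mrm}{\mathrm}
\newcommand{\rta}{\rightarrow}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Disk}{\mathsf{Disk}}
\newcommand{\Env}{\mathsf{Env}}
\newcommand{\Cov}{\mathsf{Cov}}
\newcommand{\Map}{\mathsf{Map}}
\newcommand{\uMap}{\underline{\mathsf{Map}}}
\newcommand{\ProS}{\widehat{\mathsf{S}}}
\DeclareMathOperator*{\colim}{colim}
\DeclareMathOperator{\lk}{lk}
\DeclareMathOperator{\cofib}{cofib}

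\begin{document}

\title{Stable Factorization Homology Is Not a Homotopy Invariant}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that factorization homology with values in chain complexes distinguishes homotopy equivalent closed framed manifolds in every odd dimension $n\geq 3$. This happens even for finite-dimensional connected algebras, for which Poincar\'e/Koszul duality holds. In dimension three, the Betti numbers obtained from a single algebra classify the lens spaces of a given prime order. This answers a question of Knudsen in the negative. We also determine what the theory sees in characteristic $p$. For a general operad, the mod $p$ chains on a sifted right module of finite type determine its unstable $p$-adic homotopy type.
\end{abstract}

\tableofcontents

\section{Introduction}
This paper is about how much of a framed $n$-manifold $M$ is remembered by its factorization homology in a stable $\infty$-category. The configuration spaces of $M$ form a right module $\bb{E}_M$ over the little $n$-disks operad $\mathcal{E}_n$, and for an $\mathcal{E}_n$-algebra $A$ one has
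\begin{align}\label{intro}
\int_MA\simeq \Sigma^\infty_+\bb{E}_M\circ_{\mathcal{E}_n}A.
\end{align}
When $A$ is augmented and connected, the Poincar\'e/Koszul duality of Ayala and Francis \cite{PKD} expresses (\ref{intro}) as the limit of a tower. Amabel \cite{Amabel} proved such a duality for general operads using the arity filtration of a right module. Her theorem separates the formal part of the duality from the geometry, all of which is carried by $\Sigma^\infty_+\bb{E}_M$ and its Koszul dual.

It has not been clear whether any geometry remains in this module. The spectra $\Sigma^\infty_+\msf{Conf}_j(M)$, with their $\Sigma_j$-actions, are proper homotopy invariants of $M$ \cite{AouinaKlein,KnudsenHEA,MalinElementary}. Hence so are the layers of the tower. Factorization homology is a proper homotopy invariant for commutative algebras, free algebras, and enveloping algebras of Lie algebras \cite{AF,KnudsenHEA}. Malin \cite{MalinTower} proved invariance of the induced Lie action on homology, and of the layers of the stable embedding tower. In the last problem of \cite{KnudsenSurvey}, Knudsen asks whether the module $\Sigma^\infty_+\bb{E}_M$ is itself a proper homotopy invariant, and notes that this would imply the same for stable factorization homology. We show that both statements are false.

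\begin{them}[Main Theorem]
Call an augmented $\mathcal{E}_n$-algebra in chain complexes over $\F_p$ \emph{finite and connected} if the total homology of its augmentation ideal is finite-dimensional and lies in positive degrees.
\begin{enumerate}[(1)]
\item For every prime $p\geq 5$ there is a finite and connected $\mathcal{E}_3$-algebra $A$ over $\F_p$ such that
\[H_*\int_{L(p,q)}A\cong H_*\int_{L(p,q')}A\]
as graded vector spaces if and only if $L(p,q)$ and $L(p,q')$ are homeomorphic.
\item For every odd $n\geq 5$ there is a finite and connected $\mathcal{E}_n$-algebra $A$ over $\F_7$ such that
\[H_*\int_{L(7,1)\times S^{n-3}}A\not\cong H_*\int_{L(7,2)\times S^{n-3}}A.\]
\end{enumerate}
These vector spaces are finite-dimensional in each degree, and the statements hold for all choices of framings.
\end{them}

\noindent The proof is completed in \S\ref{sec-main}. Since $L(7,1)$ and $L(7,2)$ are homotopy equivalent, we obtain counterexamples in every odd dimension $n\geq 3$.

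Our second result says exactly what factorization homology in characteristic $p$ does remember.

\begin{them}[Rigidity]
Let $p$ be a prime, and let $M$ and $N$ be framed $n$-manifolds that are interiors of compact manifolds. The following are equivalent.
\begin{enumerate}[(1)]
\item The right $\mathcal{E}_n$-modules $C_*(\bb{E}_M;\F_p)$ and $C_*(\bb{E}_N;\F_p)$ are equivalent.
\item We have $\int_MA\simeq\int_NA$ for every $\mathcal{E}_n$-algebra $A$ in every $\F_p$-linear, presentably symmetric monoidal $\infty$-category.
\item The right $\mathcal{E}_n$-modules $\Sigma^\infty_+\bb{E}_M$ and $\Sigma^\infty_+\bb{E}_N$ are equivalent after $p$-completion.
\item The right $\mathcal{E}_n$-modules of \emph{spaces} $\bb{E}_M$ and $\bb{E}_N$ are equivalent after $p$-profinite completion.
\end{enumerate}
\end{them}

\noindent This is a special case of Theorem \ref{rigidity}, which holds for a general operad. No comultiplication is assumed in (1), in contrast with Mandell's theorem \cite{Mandell}. The linear action of the operad is enough to determine the cohomology rings, the pro-$p$ fundamental groups, and the full $p$-adic homotopy types of all configuration spaces.

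The closest earlier results are unstable. Longoni and Salvatore \cite{LS} showed that the two-point configuration spaces of $L(7,1)$ and $L(7,2)$ are not homotopy equivalent, using Massey products on their universal covers. Naef \cite{Naef} and Naef--Safronov \cite{NS} related the string coproduct, and the configuration space data that defines it, to the Dennis trace of Whitehead torsion. Our linking classes are inspired by their work, although we do not use their results. See \cite{Idrissi} for recent invariance results for highly connected manifolds, and \cite{KKM} for the detection of exotic spheres by the unstable module.

The arguments for lens spaces just mentioned pass to covering spaces, which the suspension spectrum of a space does not see. Our main observation is that, in characteristic $p$, a linear \emph{module} does see the $p$-covers. The sum over all $\bb{Z}/p$-covers of a manifold, familiar from finite gauge theory \cite{DW}, can be built into the coefficient algebra. This mechanism is special to positive characteristic. We do not settle the invariance question over $\bb{Q}$, nor in even dimensions.

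In \S\ref{background} we recall right modules and $p$-profinite spaces. In \S\ref{sec-rigid} we prove a duality with no connectivity hypothesis and deduce the rigidity theorem. In \S\ref{sec-particle} we construct an explicit weight-graded algebra and use this duality to compute its factorization homology. We evaluate the answer on lens spaces in \S\ref{sec-lens}. The explicit algebra is not connected, and in \S\ref{sec-main} we replace it by a finite and connected one through an existence argument. The Appendix relates the examples to the Koszul duality arrow of \cite{Amabel} and discusses framings.

\subsection{Notation}
\begin{itemize}
\item We fix a prime $p$ and write $\F=\F_p$. Chains, cochains, and (co)homology have coefficients in $\F$ unless others are shown. A complex is \emph{perfect} if its total homology is finite-dimensional.
\item $\msf{Mod}_\F$ is the $\infty$-category of chain complexes over $\F$, and $\mathcal{V}$ is an $\F$-linear, presentably symmetric monoidal $\infty$-category. Limits, colimits, and tensor products are derived.
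\item A \emph{weight-graded} complex is a functor $\bb{N}^s\rta\msf{Mod}_\F$, where $\bb{N}^s$ is discrete. Weights add under tensor products. For $w\in\bb{N}^s$, we write $|w|$ for the sum of its entries.
\item Manifolds are smooth and have no boundary.
\item For a local system $\mathcal{K}$ of complexes on a space $B$, we write $C_*(B;\mathcal{K})$ for its colimit and $\Gamma(B;\mathcal{K})$ for its limit.
\end{itemize}

\section{Background on Right Modules}\label{background}
Let $\mathcal{O}$ be an operad in spaces, with no condition in arities $0$ and $1$, and let $\Env(\mathcal{O})$ be its symmetric monoidal envelope. A \emph{right $\mathcal{O}$-module} is a presheaf on $\Env(\mathcal{O})$, valued in spaces unless we say otherwise. An \emph{$\mathcal{O}$-algebra} is a symmetric monoidal functor out of $\Env(\mathcal{O})$. For a right module $X$ and any functor $F\colon\Env(\mathcal{O})\rta\mathcal{V}$, monoidal or not, put
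\begin{align}\label{coend}
\int_XF=\colim_{U\in\Env(\mathcal{O})_{/X}}F(U)\simeq C_*X\otimes_{\Env(\mathcal{O})}F.
\end{align}
The coend on the right shows that the functor $\int_X$ depends only on the linear module $C_*X$.

\begin{defn}
A right module $X$ is \emph{sifted} if $\Env(\mathcal{O})_{/X}$ is a sifted $\infty$-category. It has \emph{finite type} if $H_i(X(U))$ is finite-dimensional for all $i$ and $U$.
\end{defn}

Let $\Disk_n$ be the $\infty$-category of finite disjoint unions of copies of $\bb{R}^n$ and smooth embeddings. It is the envelope of an operad, whose algebras we call \emph{$n$-disk algebras}. An $n$-manifold $M$ gives a right module $\bb{E}_M=\msf{Emb}(-,M)$, and we write $\int_M$ for $\int_{\bb{E}_M}$.

If $M$ is framed, then framed embeddings give a right $\mathcal{E}_n$-module, also denoted $\bb{E}_M$. Its slice category is again $\Disk_{n/M}$. In particular, if an $\mathcal{E}_n$-algebra underlies an $n$-disk algebra, then its factorization homology does not depend on the framing. Both versions of $\bb{E}_M$ have finite type when $M$ is the interior of a compact manifold.

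We use the following facts from \cite[\S\S 2--3 and Prop. 5.1]{AF} and \cite[\S\S 5.5.2--5.5.3]{HA}. See \cite[\S 2]{AFT} for the smooth setting.

\begin{thm}[Lurie, Ayala--Francis]\label{facts}
Let $M$ be an $n$-manifold.
\begin{enumerate}[(1)]
\item The $\infty$-category $\Disk_{n/M}$ is sifted. Colimits over it may be computed over the poset of open subsets of $M$ that are diffeomorphic to objects of $\Disk_n$.
\item The functor $A\mapsto\int_MA$ is symmetric monoidal and preserves sifted colimits. It sends a commutative algebra $B$ to the tensor $M\otimes B$ in commutative algebras.
\item If $M=M'\cup_{M_0\times\bb{R}}M''$ is a collar-gluing, then
\[\int_MA\simeq\int_{M'}A\otimes_{\int_{M_0\times\bb{R}}A}\int_{M''}A.\]
\end{enumerate}
\end{thm}

\begin{lem}\label{weiss}
Let $W$ be a topological space, and suppose that each $x\in W$ is assigned a finite subset $s(x)\subset M$. Suppose that $W_U=\{x: s(x)\subset U\}$ is open for each open $U\subset M$. Then $\colim_U W_U\simeq W$, where $U$ runs over the poset in Theorem \ref{facts}(1).
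\end{lem}
\begin{proof}
The $U$ that contain a given finite set form a cofiltered poset, which is weakly contractible. Apply the Seifert--van Kampen theorem \cite[Thm. A.3.1]{HA}.
\end{proof}

\subsection{Profinite Spaces}
A space is \emph{$p$-finite} if it has finitely many components, and each component has finitely many nonzero homotopy groups, all finite $p$-groups. Such spaces are closed under finite limits. Let $\ProS$ be the $\infty$-category of pro-objects in $p$-finite spaces. It has all small limits.

For $K=\{K_\alpha\}$ in $\ProS$, set $C^*K=\colim C^*K_\alpha$ and $\pi_0K=\lim\pi_0K_\alpha$. Thus $H^0K$ is the ring of locally constant $\F$-valued functions on the profinite set $\pi_0K$. The \emph{$p$-profinite completion} $K\mapsto\widehat{K}$ is left adjoint to $\Map(*,-)\colon\ProS\rta\msf{Spaces}$, and it satisfies $C^*\widehat{K}\simeq C^*K$.

The following can be found in \cite[\S\S 2--3]{DAG13}; see also \cite{Morel,Mandell}.

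\begin{thm}\label{prop facts}\leavevmode
\begin{enumerate}[(1)]
\item The functor $C^*$ takes small limits in $\ProS$ to colimits of commutative algebras in $\msf{Mod}_\F$.
\item A map in $\ProS$ that is an isomorphism on $H^*$ is an equivalence.
\item Every element of $\pi_0K$ is represented by a map $*\rta K$.
\end{enumerate}
\end{thm}
\noindent For pullbacks of $p$-finite spaces, (1) is Dwyer's convergence theorem for the Eilenberg--Moore spectral sequence \cite{Dwyer}. The general case follows because the Ind-extension of a functor preserving finite colimits preserves all colimits.

\section{Linearized Modules for General Operads}\label{sec-rigid}
The goal of this section is to recover the completion of a sifted right module from its chains. We first express the cochains on a space of module maps as an instance of (\ref{coend}).

\subsection{The Duality Arrow}
Let $X$ be a right $\mathcal{O}$-module in spaces and $Z$ a right $\mathcal{O}$-module in $\ProS$. Define
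\[\uMap(X,Z)=\lim_{U\in(\Env(\mathcal{O})_{/X})^{\mrm{op}}}Z(U),\]
with the limit formed in $\ProS$. Since $X$ is the colimit of the representables over it, the points of $\uMap(X,Z)$ are the module maps $\widehat{X}\rta Z$.

\begin{thm}\label{duality}
If $X$ is sifted, then the canonical arrow
\[\int_XC^*Z\rta C^*\uMap(X,Z)\]
is an equivalence, naturally in $Z$.
\end{thm}
\begin{proof}
By Theorem \ref{prop facts}(1), the target is the colimit of $U\mapsto C^*Z(U)$ in commutative algebras. This colimit is sifted, so it is computed on underlying complexes \cite[Cor. 3.2.3.2]{HA}.
\end{proof}

\begin{ex}\label{covers}
Let $G=\bb{Z}/p$, and let $\Cov(U)=\Map(U,BG)$ be the groupoid of principal $G$-bundles on $U$. The cotensor $K\mapsto (BG)^K$ in $\ProS$ takes colimits of spaces to limits, and it agrees with the ordinary mapping space on finite complexes. By Lemma \ref{weiss}, a manifold $M$ is the colimit of the $U\in\Disk_{n/M}$. So for closed $M$ we obtain
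\[\colim_{U\in\Disk_{n/M}}C^*\Cov(U)\simeq C^*\Cov(M).\]
Formulas of this kind for cochain algebras are well known; compare \cite[\S 5]{AF}. In what follows it is important that Theorem \ref{duality} also applies when $C^*Z$ is not monoidal.
\end{ex}

\begin{ex}
Let $N$ be the interior of a compact manifold of dimension at least $n$, and let $Y=\msf{Emb}(-,N)$, a presheaf on $\Disk_n$. Dualizing Theorem \ref{duality} gives
\[\lim_{U\in(\Disk_{n/M})^{\mrm{op}}}C_*\msf{Emb}(U,N)\simeq \big(C^*\uMap(\bb{E}_M,\widehat{Y})\big)^\vee.\]
Thus, in any codimension, the limit of the mod $p$ stable embedding tower is the continuous homology of the limit of the $p$-profinite unstable tower. This is a relative of the pro-convergence results for cosimplicial spaces in \cite{Shipley}.
\end{ex}

\subsection{Rigidity}
\begin{thm}\label{rigidity}
Let $X$ and $Y$ be sifted right $\mathcal{O}$-modules of finite type. The following are equivalent.
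\begin{enumerate}[(1)]
\item $C_*X\simeq C_*Y$ as right modules in $\msf{Mod}_\F$.
\item $\int_XA\simeq\int_YA$ for every $\mathcal{V}$ and every $\mathcal{O}$-algebra $A$ in $\mathcal{V}$.
\item $(\Sigma^\infty_+X)^\wedge_p\simeq(\Sigma^\infty_+Y)^\wedge_p$ as right modules in spectra.
\item $\widehat{X}\simeq\widehat{Y}$ as right modules in $\ProS$.
\end{enumerate}
\end{thm}
\noindent The implication from (1) to (4) is in the spirit of Lov\'asz's theorem that finite structures are determined by counting homomorphisms \cite{Lovasz}. The equivalence it produces need not induce the given linear one.
\begin{proof}
Assume (1). We prove (4). For a right module $Z$ in $\ProS$, write $[X,Z]$ for the profinite set $\pi_0\uMap(X,Z)$, and $\mathcal{C}[X,Z]$ for its vector space of locally constant functions. By (\ref{coend}) and Theorem \ref{duality}, the equivalence in (1) gives linear isomorphisms
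\[\theta_Z\colon\mathcal{C}[X,Z]\xrightarrow{\cong}\mathcal{C}[Y,Z]\]
that are natural in $Z$.

Let $S$ be a finite set of pairs $(U,i)$, with $U\in\Env(\mathcal{O})$ and $i\geq 0$. For $Z=\widehat{X}$ or $Z=\widehat{Y}$, let $I_S(Z)\subset[X,Z]$ consist of the maps that induce isomorphisms $H^iZ(U)\rta H^iX(U)$ for all $(U,i)\in S$. This subset is open and closed. Indeed, take $z\in H^iZ(U)$ and $x\in H_iX(U)$, and choose a finite complex $K\rta X(U)$ carrying $x$. The matrix entry $f\mapsto\langle f^*z,x\rangle$ factors through the map from $\uMap(X,Z)$ to the $p$-finite space $\Map(K,K(\F,i))$, so it is locally constant. By the finite type hypothesis, membership in $I_S(Z)$ depends on finitely many such entries.

We claim that $I_S(\widehat{Y})$ is nonempty. Let $\chi\in\mathcal{C}[X,\widehat{X}]$ be the characteristic function of $I_S(\widehat{X})$. It is nonzero at the identity. Hence $\theta_{\widehat{X}}(\chi)$ is nonzero at some $g\colon\widehat{Y}\rta\widehat{X}$. Let $g^*$ denote pullback of functions along postcomposition with $g$. Naturality gives
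\[\theta_{\widehat{Y}}(g^*\chi)(\mrm{Id})=\big(g^*\theta_{\widehat{X}}(\chi)\big)(\mrm{Id})=\theta_{\widehat{X}}(\chi)(g)\neq 0.\]
So $g^*\chi\neq 0$, and there is an $f\colon\widehat{X}\rta\widehat{Y}$ with $gf\in I_S(\widehat{X})$. Then $f^*\colon H^iY(U)\rta H^iX(U)$ is surjective for $(U,i)\in S$. By (1), its source and target have the same finite dimension. Thus $f\in I_S(\widehat{Y})$, proving the claim.

Since $[X,\widehat{Y}]$ is compact, the sets $I_S(\widehat{Y})$ have a common element. By Theorem \ref{prop facts}(3), it is represented by a module map $\widehat{X}\rta\widehat{Y}$. This map is an equivalence by Theorem \ref{prop facts}(2). This proves (4).

Next we show that (4) implies (3). Let $K$ be a space with finite-dimensional homology in each degree, and write $\widehat{K}=\{K_\alpha\}$. Consider the map of pro-spectra
\[\{\tau_{\leq m}(\Sigma^\infty_+K/p^m)\}_m\rta\{\tau_{\leq m}(\Sigma^\infty_+K_\alpha/p^m)\}_{\alpha,m}.\]
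Every term is a finite extension of shifts of $H\F$. The map is an isomorphism on continuous cohomology, which is $H^*K$ on both sides. It is therefore a pro-equivalence. The limit of the source is $(\Sigma^\infty_+K)^\wedge_p$, and the limit of the target is a functor of $\widehat{K}$. Applying this to the values of $X$ and $Y$ gives (3).

Tensoring with $H\F$ shows that (3) implies (1), and (\ref{coend}) shows that (1) implies (2). Finally, take $\mathcal{V}=\msf{Fun}(\Env(\mathcal{O})^{\mrm{op}},\msf{Mod}_\F)$ with Day convolution, and let $A$ be the linearized Yoneda embedding. Then $\int_XA\simeq C_*X$, so (2) implies (1).
\end{proof}

By Theorem \ref{facts}(1), the modules $\bb{E}_M$ are sifted. The rigidity theorem of the introduction follows, as does its analogue for unframed manifolds and $\Disk_n$.

\begin{rmk}
Siftedness cannot be dropped. Over the trivial operad, place $\bb{CP}^2$ and $S^2\vee S^4$ in arity one. The resulting modules satisfy (1) but not (4).
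\end{rmk}

Theorem \ref{rigidity} allows $\mathcal{V}$ to vary, so it does not produce an algebra in $\msf{Mod}_\F$ that separates two given manifolds. We now construct one.

\section{The Particle Algebra}\label{sec-particle}
In this section we define an $n$-disk algebra out of colored configurations in covering spaces. The goal is to write its factorization homology as a sum over covers.

\begin{convention}
From now on $p\geq 5$ and $G=\bb{Z}/p$. A \emph{cover} is a principal $G$-bundle. A \emph{quadruple} is an ordered list $Q=(g,g';h,h')$ of four distinct elements of $G$. A \emph{color} is either a quadruple or the extra symbol $\bullet$. A \emph{weight} is a function $w$ from the finite set of colors to $\bb{N}$.
\end{convention}

\begin{defn}
Let $\pi\colon P\rta M$ be a cover of an $n$-manifold. Let $X_w(P)$ be the space of families of finite subsets $\xi_c\subset P$, one for each color $c$, such that
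\begin{itemize}
\item $\xi_c$ has $w(c)$ elements and $\pi$ is injective on $\xi_c$, and
\item for each $Q=(g,g';h,h')$, the set $\xi_Q$ is disjoint from $h\xi_\bullet\cup h'\xi_\bullet$.
\end{itemize}
Let $Y_w(P)\subset X_w(P)$ be the closed subspace where $\xi_Q$ meets $g\xi_\bullet\cup g'\xi_\bullet$ for some $Q=(g,g';h,h')$. Set
\[K_w(P)=C_*(X_w(P),Y_w(P)).\]
\end{defn}

These pairs are continuously functorial in equivariant embeddings. Let $\Disk_n^G$ be the $\infty$-category of covers of objects of $\Disk_n$ and equivariant embeddings.

\begin{lem}\label{K props}\leavevmode
\begin{enumerate}[(1)]
\item $K=(K_w)_w$ is a symmetric monoidal functor from $\Disk_n^G$ to weight-graded complexes.
\item For $P\in\Disk_n^G$, the complex $K_w(P)$ is perfect.
\item For $P\in\Disk_n^G$ and $w\neq 0$, the norm $K_w(P)_{hG}\rta K_w(P)^{hG}$ is an equivalence.
\item For any cover $P\rta M$, we have $\colim_{U\in\Disk_{n/M}}K_w(P|_U)\simeq K_w(P)$.
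\end{enumerate}
\end{lem}
\begin{proof}
The space $X_w(P)$ is a manifold, and $Y_w(P)$ is locally a finite union of linear subspaces. So the inclusion is a cofibration, and $K_w(P)$ is the reduced chain complex of $X_w(P)/Y_w(P)$. The defining conditions only relate points in the same fiber of $\pi$. The quotient for $P\sqcup P'$ is therefore the wedge, over $w=v+v'$, of the smash products of the quotients for $P$ in weight $v$ and for $P'$ in weight $v'$. This proves (1).

For $P\in\Disk^G_n$, the pair is the quotient of a semialgebraic pair by a free action of a finite group. This gives (2).

If $w\neq 0$, then some $\xi_c$ is nonempty. Since $\pi$ is injective on $\xi_c$, no nonzero element of $G$ preserves it. Thus $G$ acts freely on a finite-dimensional pair, and $K_w(P)$ is equivalent to a bounded complex of free $\F[G]$-modules. This gives (3).

For (4), apply Lemma \ref{weiss} to $X_w(P)$ and $Y_w(P)$, assigning to a configuration its image in $M$.
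\end{proof}

The quotient functor $\Disk^G_n\rta\Disk_n$ is a right fibration with fiber $\Cov(U)$ over $U$. Algebras over $\Disk_n^G$ are $n$-disk algebras with a $G$-action \cite[\S 2.3.4 and \S 5.4.2]{HA}, and restriction along the quotient functor equips an algebra with the trivial action.

\begin{defn}
The \emph{particle algebra} is the weight-graded $n$-disk algebra $\mathcal{A}=K^{hG}$.
\end{defn}

The counit $\mathcal{A}\rta K$ induces maps, natural in $U\in\Disk_n$,
\begin{align}\label{A of U}
\mathcal{A}_w(U)\rta\Gamma(\Cov(U);K_w).
\end{align}
If $U$ has $j$ components, then $\Cov(U)\simeq BG^j$, and (\ref{A of U}) is a finite sum of K\"unneth maps $\bigotimes_iV_i^{hG}\rta(\bigotimes_iV_i)^{hG^j}$. The $V_i$ are perfect by Lemma \ref{K props}(2), so (\ref{A of U}) is an equivalence.

\begin{thm}\label{sum over covers}
Let $M$ be a closed connected $n$-manifold and let $w\neq 0$. Then
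\[\Big(\int_M\mathcal{A}\Big)_w\simeq\bigoplus_{[P]\in H^1(M;G)}K_w(P)_{hG}.\]
\end{thm}
\begin{proof}
Write $R(U)=C^*\Cov(U)$ and $R(M)=C^*\Cov(M)$. By (\ref{A of U}), $\mathcal{A}_w(U)$ is naturally an $R(U)$-module. All colimits below are over $U\in\Disk_{n/M}$.

Relative tensor products commute with sifted colimits in their three variables jointly, and $\colim R(U)\simeq R(M)$ by Example \ref{covers}. Hence
\begin{align}\label{step1}
\colim\big(R(M)\otimes_{R(U)}\mathcal{A}_w(U)\big)\simeq R(M)\otimes_{R(M)}\colim\mathcal{A}_w(U)\simeq\Big(\int_M\mathcal{A}\Big)_w.
\end{align}

Let $\rho\colon\Cov(M)\rta\Cov(U)$ be the restriction. For a local system $\mathcal{K}$ on $\Cov(U)\simeq BG^j$ there is a natural map
\[R(M)\otimes_{R(U)}\Gamma(\Cov(U);\mathcal{K})\rta\Gamma(\Cov(M);\rho^*\mathcal{K}).\]
It is an equivalence for the constant system $\F$, and both sides are exact in $\mathcal{K}$. Since $G^j$ is a $p$-group, every local system with perfect fiber is a finite extension of shifts of $\F$. So the map is an equivalence for $\mathcal{K}=K_w$.

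The groupoid $\Cov(M)$ is a finite disjoint union of copies of $BG$, indexed by $H^1(M;G)$. Using Lemma \ref{K props}(3), we get equivalences, natural in $U$,
\[R(M)\otimes_{R(U)}\mathcal{A}_w(U)\simeq\bigoplus_{[P]}K_w(P|_U)^{hG}\simeq\bigoplus_{[P]}K_w(P|_U)_{hG}.\]
Homotopy orbits commute with colimits. The theorem now follows from (\ref{step1}) and Lemma \ref{K props}(4).
\end{proof}

We only need the following weights. For a set $I$ of quadruples, let $w_I$ take the value $1$ on $I\cup\{\bullet\}$ and $0$ elsewhere. For $Q=(g,g';h,h')$ and $x\in P$, put
\[P_x^\circ=P\setminus\{hx,h'x\},\qquad\mathcal{K}_Q(x)=C_*(P_x^\circ,\{gx,g'x\}).\]
This is a $G$-equivariant local system on $P$, and hence a local system on $M$. Remembering the particle of color $\bullet$ makes $(X_{w_I}(P),Y_{w_I}(P))$ a bundle of pairs over $P$. Its fiber is the product over $Q\in I$ of the pairs just described. Therefore
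\begin{align}\label{local system}
K_{w_I}(P)_{hG}\simeq C_*\Big(M;\bigotimes_{Q\in I}\mathcal{K}_Q\Big).
\end{align}
In particular, this complex is perfect when $M$ is closed.

\begin{lem}\label{trivial cover}
Let $M$ be closed, connected, and oriented, and let $P$ be the trivial cover. Then the Betti numbers of (\ref{local system}) depend only on $I$ and the mod $p$ Betti numbers of $M$.
\end{lem}
\begin{proof}
The four marked points lie on different sheets, so
\[\mathcal{K}_Q(x)\simeq C_*(M\setminus x)^{\oplus 2}\oplus C_*(M,x)^{\oplus 2}\oplus C_*(M)^{\oplus(p-4)}.\]
The composites
\[C_*(M\setminus x)\rta C_*(M)\rta\tau_{\leq n-1}C_*(M),\qquad\tau_{\geq 1}C_*(M)\rta C_*(M)\rta C_*(M,x)\]
are equivalences of local systems in $x$. Thus $\mathcal{K}_Q$ is constant, and the K\"unneth theorem applies.
\end{proof}

\section{Linking Classes on Lens Spaces}\label{sec-lens}
In this section we compute the contribution of the connected covers of a lens space. It is governed by the way chords of a regular $p$-gon cross.

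Place $G$ on the unit circle by $g\mapsto\zeta^g$, where $\zeta=e^{2\pi i/p}$. For $Q=(g,g';h,h')$, let $\delta$ be the characteristic function of the counterclockwise arc from $h$ to $h'$, and set
\[\lk(Q)=\delta(g)-\delta(g')\in\{0,\pm 1\}.\]
This is nonzero exactly when the chords $gg'$ and $hh'$ cross. For $a\in\F^\times$, write $aQ=(ag,ag';ah,ah')$.

Let $a,b\in\F^\times$, and let $P_{a,b}$ be the sphere $S^3\subset\bb{C}^2$ with $g$ acting by $(\zeta^{ag},\zeta^{bg})$. The spaces $P_x^\circ\simeq S^2$ form a bundle over $P_{a,b}/G$ with sections $gx$ and $g'x$. Orient each fiber as the boundary of a small ball around $hx$. There is a unique degree two integral cohomology class on the total space, relative to the section $g'x$, that restricts to the orientation class on each fiber.

\begin{defn}
The \emph{linking class} $c_Q\in H^2(P_{a,b}/G;\bb{Z})$ is the pullback of this class along the section $gx$.
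\end{defn}

The local system $\mathcal{K}_Q$ is the cofiber of $C_*(\{gx,g'x\},g'x)\rta C_*(P_x^\circ,g'x)$. By the definition of $c_Q$, this says
\begin{align}\label{cofiber}
\mathcal{K}_Q\simeq\cofib\big(c_Q\colon\F\rta\F[2]\big).
\end{align}
Let $u$ be the Chern class of the character $g\mapsto\zeta^g$. It generates $H^2(P_{a,b}/G;\bb{Z})\cong H^2(P_{a,b}/G;\F)\cong\F$.

\begin{prop}\label{linking}
We have
\[c_Q=\pm\big(b\lk(aQ)+a\lk(bQ)\big)u.\]
In particular, $c_Q=0$ if and only if $\lk(aQ)=\lk(bQ)=0$.
\end{prop}
\begin{proof}
The group $G$ acts through the diagonal torus $T\subset U(2)$, and the bundle $x\mapsto P_x^\circ$ over $S^3$ is $T$-equivariant, as are its two sections. So $c_Q$ is the restriction of a class
\[\tilde{c}\in H^2_T(S^3;\bb{Z})=H^2(BT;\bb{Z})=\bb{Z}u_1\oplus\bb{Z}u_2,\]
where $u_1$ and $u_2$ are the Chern classes of the coordinate characters.

The coefficient of $u_2$ is found by restricting to the point $x=(1,0)$ and its stabilizer $1\times S^1$. The four marked points then lie on the fixed circle $S^1\times 0$, in the positions $aQ$. The space $P^\circ_x$ retracts equivariantly onto a small sphere around $hx$. This is the sphere $S(\bb{R}\oplus\bb{C})$, where $\bb{R}$ is the counterclockwise tangent line and $\bb{C}$ is the second coordinate. The counterclockwise arc from $hx$ to $h'x$ retracts to the positive pole, and the other arc retracts to the negative pole.

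If $gx$ and $g'x$ lie on the same arc, the restriction of $\tilde{c}$ is zero. Otherwise it is the Thom class of $S(\bb{R}\oplus\bb{C})$ relative to one pole, restricted to the other pole. This is the Euler class $\pm u_2$, and the sign changes when the poles are exchanged. Hence the coefficient of $u_2$ is $\varepsilon\lk(aQ)$, for a sign $\varepsilon$ independent of $a$, $b$, and $Q$.

Exchanging the two coordinates preserves the orientation of $S^3$. So the coefficient of $u_1$ is $\varepsilon\lk(bQ)$, with the same $\varepsilon$. Restriction to $G$ sends $u_1$ to $au$ and $u_2$ to $bu$, which gives the formula.

If $a\neq\pm b$, then $b\lk(aQ)+a\lk(bQ)$ vanishes in $\F$ only when both terms do. If $a=\pm b$, the two terms are equal, because $\lk(-Q)=-\lk(Q)$. Since $p$ is odd, the same conclusion holds.
\end{proof}

For $y\in\F^\times$, let $I_y$ be the set of all quadruples of the form $(0,1;t,t+y)$.

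\begin{lem}\label{chords}
Let $a\in\F^\times$. Then $\lk(aQ)=0$ for all $Q\in I_y$ if and only if $a\in\{\pm 1,\pm y^{-1}\}$.
\end{lem}
\begin{proof}
We are asking whether the chord from $0$ to $a$ crosses some rotation of the chord from $0$ to $ay$. A side of the polygon crosses nothing, which covers the cases $a=\pm 1$ and $ay=\pm 1$. Otherwise the two chords span $r$ and $r'$ sides, in some order, with $2\leq r\leq r'<p/2$. The chords $\{0,r\}$ and $\{1,1+r'\}$ cross, since $0<1<r<1+r'<p$. Rotating this pair gives the required crossing.
\end{proof}

Recall that $L(p,q)=P_{1,q}/G$, and that $L(p,q)$ and $L(p,q')$ are homeomorphic if and only if $q'=\pm q^{\pm 1}$ in $\F$ \cite{Brody}. In that case they are diffeomorphic.

\begin{thm}\label{dim 3}
If $L(p,q)$ and $L(p,q')$ are not homeomorphic, then for some $y$ the complexes $\int_{L(p,q)}\mathcal{A}$ and $\int_{L(p,q')}\mathcal{A}$ have different Betti numbers in weight $w_{I_y}$.
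\end{thm}
\begin{proof}
Let $M=L(p,q)$, $I=I_y$, and $\ell=|I|$. The nontrivial covers of $M$ are the $P_{a,aq}$ for $a\in\F^\times$. Fix one. By (\ref{cofiber}), the fiber of $\bigotimes_{Q\in I}\mathcal{K}_Q$ has homology $\F$ in degree $\ell$, has homology $\F^{I}$ in degree $\ell+1$, and has none in lower degrees. The $(\ell+1)$-truncation of this local system is the cofiber of
\[(\pm c_Q)_{Q\in I}\colon\F[\ell-1]\rta\F[\ell+1]^{I}.\]
We get an exact sequence
\[H_2(M)\xrightarrow{(\pm c_Q)}\F^I\rta H_{\ell+1}\Big(M;\bigotimes_{Q\in I}\mathcal{K}_Q\Big)\rta H_1(M)\rta 0.\]
The third term has dimension $\ell+1$ if every $c_Q$ vanishes, and dimension $\ell$ otherwise.

Now sum over covers using Theorem \ref{sum over covers} and (\ref{local system}). By Lemma \ref{trivial cover}, Proposition \ref{linking}, and Lemma \ref{chords},
\[\dim H_{\ell+1}\Big(\int_{L(p,q)}\mathcal{A}\Big)_{w_I}=\kappa_y+\nu_y(q),\]
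where $\kappa_y$ does not depend on $q$, and
\[\nu_y(q)=\#\big\{a\in\F^\times: a,\,aq\in\{\pm 1,\pm y^{-1}\}\big\}.\]

Suppose that $\nu_y(q)=\nu_y(q')$ for all $y$. We have $\nu_1(q)>0$ if and only if $q=\pm 1$. So either $q$ and $q'$ both lie in $\{\pm 1\}$, or neither does. In the second case, the element $a=q^{-1}$ shows that $\nu_q(q)>0$. Then $\nu_q(q')>0$, so $q'$ is a ratio of two elements of $\{\pm 1,\pm q^{-1}\}$. In both cases $q'=\pm q^{\pm 1}$.
\end{proof}

\begin{ex}
For $p=7$ we have $\nu_1(1)=2$ and $\nu_1(2)=0$. So one Betti number for $L(7,1)$ exceeds the corresponding one for $L(7,2)$ by two.
\end{ex}

\begin{thm}\label{high dim}
Let $p=7$, let $d\geq 2$ be even, and let $\mathcal{A}$ be the particle algebra in dimension $n=d+3$. Let $Q=(0,2;1,3)$. Then $\int_{L(7,1)\times S^d}\mathcal{A}$ and $\int_{L(7,2)\times S^d}\mathcal{A}$ have different Betti numbers in weight $w_{\{Q\}}$.
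\end{thm}
\begin{proof}
By Lemma \ref{trivial cover}, the trivial covers contribute equally. The other covers of $L(7,q)\times S^d$ are the products $P\times S^d$ with $P=P_{a,aq}$. Write $Q=(g,g';h,h')$. Over a point $(x,z)\in P\times S^d$, the twice punctured cover is
\[W=(P_x^\circ\times S^d)\cup(P\times(S^d\setminus z)).\]
The projection $W\rta P$ restricts to an equivalence on $P\times(S^d\setminus z)$. Together with excision, this gives a splitting of local systems
\[C_*W\simeq C_*P\oplus\big(C_*P_x^\circ\otimes C_*(S^d,S^d\setminus z)\big).\]
The point $z$ defines a map of local systems $\F\rta C_*(S^d,S^d\setminus z)\simeq\F[d]$. This is the Euler class $e$ of $S^d$, which is twice a generator and hence nonzero.

Use the section $g'x$ to split $C_*P$ and $C_*P_x^\circ$, so that
\[C_*W\simeq\F\oplus\F[3]\oplus\F[d]\oplus\F[d+2].\]
The sections $gx$ and $g'x$ are homotopic in the unpunctured sphere bundle, through a path in the torus $T$. So the marked points $(g'x,z)$ and $(gx,z)$ have coordinates $(1,0,e,0)$ and $(1,0,e,c_Q\times e)$. Taking the cofiber, the local system in (\ref{local system}) is
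\[\F[3]\oplus\F[d]\oplus\cofib\big(c_Q\times e\colon\F\rta\F[d+2]\big).\]
The total homology of $L(7,q)\times S^d$ has dimension $8$. Cap product with $c_Q\times e$ has rank $2$ when $c_Q\neq 0$. So the cover contributes total dimension $32$ if $c_Q=0$, and $28$ otherwise.

The quadruples $Q$, $2Q$, and $3Q$ are $(0,2;1,3)$, $(0,4;2,6)$, and $(0,6;3,2)$. Thus $\lk(aQ)=0$ exactly when $a=\pm 3$. By Proposition \ref{linking}, the class $c_Q$ vanishes for two covers when $q=1$, and for none when $q=2$.
\end{proof}

\section{Proof of the Main Theorem}\label{sec-main}
The particle algebra contains $C^*BG$ in weight zero, so it is neither finite nor connected. We remove this defect with a Rees construction. Throughout this section, \emph{algebra} means $n$-disk algebra.

\begin{defn}
A weight-graded algebra $B$ is \emph{admissible} if the unit $\F\rta B_0$ is an equivalence and each $B_v$ is perfect.
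\end{defn}

For $m\geq 0$, setting the weights with $|v|>m$ equal to zero gives a quotient algebra of $B$. This \emph{truncation} does not change factorization homology in weights $|v|\leq m$. Taking $m=0$ shows that an admissible algebra is augmented.

\begin{lem}\label{bounds}
Let $B$ be admissible and let $M$ be closed. Then each $(\int_MB)_v$ is perfect. If $B$ has only finitely many nonzero weights, there is a constant $C$ such that $(\int_MB)_v$ has homology only in degrees $[-C|v|,C|v|]$ for all $v$.
\end{lem}
\begin{proof}
By truncating, we may assume that $B$ has finitely many nonzero weights. Call a weight-graded complex \emph{tame} if it is $\F$ in weight zero, is perfect in each weight, and satisfies such a linear bound. Then $B$ is tame, and tensor products of tame complexes are tame.

Let $V$ and $V'$ be tame modules over a tame associative algebra $S$. The skeletal filtration of $(V\otimes_SV')_v$ has layers $(V\otimes(S/\F)^{\otimes j}\otimes V')_v[j]$, and these vanish for $j>|v|$. So $V\otimes_SV'$ is tame. By Theorem \ref{facts}(3) and induction on $j$, the factorization homology of $S^j\times\bb{R}^{n-j}$ is tame. Induction over a handle decomposition now gives the result for $M$.
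\end{proof}

We identify increasingly $\bb{N}$-filtered objects with graded modules over $\F[t]$, where $t$ has degree $0$ and weight $1$ in a new weight grading. The next lemma uses the standard technique of filtered cell attachments, as in \cite{GKRW}.

\begin{lem}\label{rees}
Let $A$ be a weight-graded algebra whose total homology has countable dimension. There is an algebra $R$ in graded $\F[t]$-modules that is admissible as an algebra over $\F$ and satisfies $R[t^{-1}]\simeq A\otimes\F[t^{\pm 1}]$.
\end{lem}
\begin{proof}
By countability and the small object argument, $A$ is the colimit of a sequence $\F=A^{(0)}\rta A^{(1)}\rta\cdots$ in which each step attaches one cell. That is, $A^{(i+1)}$ is the pushout of
\[\F\leftarrow\msf{Free}(\F[d_i])\rta A^{(i)},\]
with $\F[d_i]$ placed in a single weight.

Suppose we have a filtered algebra $R^{(i)}$ with colimit $A^{(i)}$. The attaching map $\F[d_i]\rta A^{(i)}$ lifts to some finite stage of the filtration. Choose $j_i\geq 1$ strictly larger than this stage and than all earlier $j$'s. Define $R^{(i+1)}$ by attaching the cell in filtration $j_i$, and let $R=\colim R^{(i)}$.

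The colimit and associated graded functors are symmetric monoidal and preserve colimits. So the colimit of the filtration on $R$ is $A$, which is the statement about $R[t^{-1}]$. Every attaching map is null in the associated graded. Hence $\mrm{gr}\,R$ is free on one generator in each of the filtrations $j_0<j_1<\cdots$. The space $\msf{Emb}(\bigsqcup_j\bb{R}^n,\bb{R}^n)$ has the homotopy type of a finite free $\Sigma_j$-complex. It follows that $\mrm{gr}_0R\simeq\F$ and that each $\mrm{gr}_jR$ is perfect. Thus $R$ is admissible.
\end{proof}

\begin{prop}\label{make admissible}
Let $M$ and $N$ be closed connected $n$-manifolds with isomorphic integral homology groups, and let $A$ be as in Lemma \ref{rees}. Suppose that $(\int_MA)_w$ and $(\int_NA)_w$ are perfect and have different Betti numbers. Then there are an admissible algebra $B$ and a weight $v$ such that $(\int_MB)_v$ and $(\int_NB)_v$ have different Betti numbers.
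\end{prop}
\begin{proof}
Take $R$ from Lemma \ref{rees}. For a graded $\F[t]$-module $E$, let $\F[t]\oplus\epsilon E$ be the trivial square-zero extension, with $\epsilon$ of weight $1$ in one more weight grading. Put
\[R_E=R\otimes_{\F[t]}(\F[t]\oplus\epsilon E).\]
This algebra is admissible when $E$ is $\F[t]$ or $\F[t]/t^r$. We show that one of these choices works.

Let $\Phi_M(E)$ be the part of $\int_MR_E$ of $\epsilon$-weight one, where factorization homology is formed over $\F$. By Theorem \ref{facts}(2),
\[\int_MR_E\simeq\int_MR\otimes_{M\otimes\F[t]}\big(M\otimes(\F[t]\oplus\epsilon E)\big).\]
Consider the functor that sends an $\bb{N}$-graded commutative algebra to the pair consisting of its weight zero algebra and its weight one module. It preserves colimits, since the square-zero extension is right adjoint to it. Applying this to $M\otimes(\F[t]\oplus\epsilon E)$ gives
\[\Phi_M(E)\simeq\colim_{x\in M}\Big(\int_MR\otimes_{\F[t],x}E\Big),\]
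where $\F[t]$ acts through the map $\F[t]\rta M\otimes\F[t]$ given by $x$. In particular, $\Phi_M$ preserves colimits.

Since $M$ is connected, inverting $t$ at one point inverts it at every point. So for each $x$, the natural map from $\int_MR\otimes_{\F[t],x}\F[t^{\pm 1}]$ to $\int_M(R[t^{-1}])$ is an equivalence. Therefore
\begin{align}\label{localized}
\Phi_M(\F[t^{\pm 1}])\simeq C_*M\otimes\int_MA\otimes\big(M\otimes\F[t^{\pm 1}]\big).
\end{align}
As $\F[t^{\pm 1}]$ is the group algebra of $\bb{Z}$, the last factor is the chain complex of $\Omega^\infty(M_+\wedge H\bb{Z})$. Its part of $t$-weight zero is the chain complex of $J_M=\prod_{i\geq 1}K(H_i(M;\bb{Z}),i)$.

Let $V_j(M)$ be the part of $\Phi_M(\F[t])$ of weight $w$ and $t$-weight $j$. It is perfect by Lemma \ref{bounds}. Multiplication by $t$ on $E=\F[t]$ gives maps $V_j(M)\rta V_{j+1}(M)$. The cofiber of $V_j(M)\rta V_{j+r}(M)$ is the part of $\Phi_M(\F[t]/t^r)$ of weight $w$ and $t$-weight $j+r$. By (\ref{localized}),
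\begin{align}\label{colimit}
\colim_jV_j(M)\simeq C_*(M\times J_M)\otimes\Big(\int_MA\Big)_w.
\end{align}

Suppose that none of our algebras $R_E$ distinguishes $M$ from $N$ in any weight. Then the Betti numbers of the $V_j$, and of the cofibers of $V_j\rta V_{j+r}$, are the same for $M$ and $N$. By the long exact sequence and induction on $i$, so are the ranks of the maps $H_iV_j\rta H_iV_{j+r}$. Hence so is
\[\dim\colim_jH_iV_j=\sup_j\,\inf_r\,\mrm{rank}(H_iV_j\rta H_iV_{j+r}).\]
The spaces $M\times J_M$ and $N\times J_N$ have the same Poincar\'e series, which is a power series with constant term $1$. Cancelling it in (\ref{colimit}) shows that $(\int_MA)_w$ and $(\int_NA)_w$ have the same Betti numbers. This is a contradiction.
\end{proof}

It remains to forget the weights without losing the difference.

\begin{prop}\label{forget weights}
Let $(M_i,N_i)$ be finitely many pairs of closed $n$-manifolds. Suppose that for each $i$ there is an admissible algebra whose factorization homologies over $M_i$ and $N_i$ have different Betti numbers in some weight. Then there is a single finite and connected algebra $A$ such that, for every $i$, the Betti numbers of $\int_{M_i}A$ and $\int_{N_i}A$ are finite and differ in some degree.
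\end{prop}
\begin{proof}
Tensor the given algebras together, keeping their weight gradings separate. By Theorem \ref{facts}(2), the result is an admissible algebra $B$, graded by some $\bb{N}^s$, which distinguishes $M_i$ from $N_i$ in some weight $v_i$. Truncate $B$ at $m=\max|v_i|$. Let $C$ be a constant as in Lemma \ref{bounds} that works for $B$ itself and for all the $M_i$ and $N_i$.

Put $\beta_j=D+(m+1)^j$ for $1\leq j\leq s$. If $D$ is large, then $\beta\cdot v\neq\beta\cdot v_i$ whenever $v\neq v_i$. Indeed, equality forces $|v|=|v_i|$, and then $v=v_i$ by uniqueness of expansions in base $m+1$. Since $\beta\cdot v\geq|v|$, the ratios
\[\frac{|v|+|v_i|}{|\beta\cdot(v-v_i)|},\qquad v\neq v_i,\]
are bounded. So a large even multiple $\alpha$ of $\beta$ satisfies $\alpha_j>C$ for all $j$, and
\begin{align}\label{gap}
|\alpha\cdot(v-v_i)|>C(|v|+|v_i|)\quad\text{for all $i$ and all $v\neq v_i$}.
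\end{align}

The entries of $\alpha$ are even, so the functor $V\mapsto\bigoplus_vV_v[\alpha\cdot v]$ from weight-graded complexes to complexes is symmetric monoidal. It also preserves colimits. Let $A$ be the image of $B$. Then $A$ is finite and connected, and
\[\int_MA\simeq\bigoplus_v\Big(\int_MB\Big)_v[\alpha\cdot v].\]
For $M=M_i$ or $N_i$, only finitely many summands contribute in each degree. By (\ref{gap}), only the summand indexed by $v_i$ contributes in the degrees within $C|v_i|$ of $\alpha\cdot v_i$. The Betti numbers differ in one of these degrees.
\end{proof}

\begin{proof}[Proof of the Main Theorem]
The homology of the particle algebra has countable dimension. By Theorem \ref{sum over covers} and (\ref{local system}), its factorization homology over a closed connected manifold is perfect in each weight $w_I$.

For (1), consider the finitely many pairs of non-homeomorphic lens spaces of order $p$. They have isomorphic integral homology, so Theorem \ref{dim 3} and Proposition \ref{make admissible} give an admissible algebra for each pair. Proposition \ref{forget weights} gives one finite and connected algebra that separates all the pairs. Conversely, homeomorphic lens spaces are diffeomorphic, so they have the same factorization homology.

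For (2), argue in the same way with Theorem \ref{high dim}. The manifolds $L(7,q)\times S^{n-3}$ admit framings, since $L(7,q)$ is parallelizable and $TS^{n-3}\oplus\bb{R}$ is trivial.

In both cases we have produced an $n$-disk algebra. The factorization homology of its underlying $\mathcal{E}_n$-algebra is therefore independent of the framing.
\end{proof}

By (\ref{coend}), we obtain the answer to Knudsen's question.

\begin{cor}\label{knudsen}
For every odd $n\geq 3$ there are homotopy equivalent closed parallelizable $n$-manifolds $M$ and $N$ such that, for all framings, the right $\mathcal{E}_n$-modules $\Sigma^\infty_+\bb{E}_M$ and $\Sigma^\infty_+\bb{E}_N$ are not equivalent. They remain inequivalent after tensoring with $H\F_7$. The same holds for the unframed modules over $\Disk_n$.
\end{cor}

\appendix
\section{Comparison with Poincar\'e/Koszul Duality}
The operads in \cite{Amabel} are nonunital. We check here that our results hold in that setting, and then discuss the choice of framings.

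\subsection{The Arity Filtration}
Let $\bb{E}_M^{nu}$ be the positive arity part of $\Sigma^\infty_+\bb{E}_M$, regarded as a right module over the nonunital operad $\mathcal{E}_n^{nu}$. For an augmented algebra $A=\mathbf{1}\oplus\bar{A}$ in $\mathcal{V}$, there is an equivalence
\begin{align}\label{nonunital}
\int_MA\simeq\mathbf{1}\oplus\int_{\bb{E}_M^{nu}}\bar{A}.
\end{align}
Indeed, both sides preserve sifted colimits, and the natural map between them is an equivalence on free algebras. Compare the appendix of \cite{Amabel}.

\begin{cor}
Let $M$ and $N$ be $L(7,1)$ and $L(7,2)$, or their products with $S^{n-3}$ for odd $n\geq 5$. Let $A$ be the algebra of the Main Theorem. Then the Koszul duality arrow
\[\int_{\bb{E}_M^{nu}}\bar{A}\rta\int^{\msf{Bar}\,\bb{E}_M^{nu}}\msf{Bar}\,\bar{A}\]
is an equivalence, as is the one for $N$. The two arity towers have equivalent layers but inequivalent limits. For all large $j$, the truncated modules $(\bb{E}^{nu}_M)_{\leq j}$ and $(\bb{E}^{nu}_N)_{\leq j}$ are inequivalent.
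\end{cor}
\begin{proof}
The main theorem of \cite{Amabel} says that the arrow is an equivalence for a connective operad, a uniformly bounded below module, and a $0$-connected algebra. The $j$th layer of the tower is $C_*\msf{Conf}_j(M)\otimes_{\Sigma_j}(L\bar{A})^{\otimes j}$, where $L\bar{A}$ is the cotangent complex. It is a homotopy invariant of $M$ by \cite[Thm. C]{KnudsenHEA}. Since $\bar{A}$ is $0$-connected, the fiber of the map from $\int_{\bb{E}_M^{nu}}\bar{A}$ to the $j$th stage has homology only in degrees greater than $j$. The remaining claims follow from (\ref{nonunital}) and the Main Theorem.
\end{proof}

\begin{rmk}
For connected manifolds, condition (1) of the rigidity theorem may be replaced by an equivalence of nonunital modules. To see this, let $A$ be any $\mathcal{E}_n$-algebra in $\mathcal{V}$. The product $A\times\mathbf{1}$ is augmented, with augmentation ideal $A$. It is an algebra over $\F\times\F$, and $M\otimes(\F\times\F)\simeq\F\times\F$ for connected $M$ by Theorem \ref{prop facts}(1). Theorem \ref{facts}(2) then gives $\int_M(A\times\mathbf{1})\simeq(\int_MA)\times\mathbf{1}$. By (\ref{nonunital}), we have $\int_MA\simeq\int_{\bb{E}^{nu}_M}A$. So an equivalence of the linearized nonunital modules implies condition (2).
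\end{rmk}

\subsection{Framings}
Any homotopy equivalence between framed $n$-manifolds is covered by a framing-preserving isomorphism of tangent bundles. One might hope to rescue homotopy invariance by asking for more, namely that the equivalence respect the induced trivializations of the Spivak fibrations. The three-dimensional example rules this out too.

Let $M$ be a lens space of order $7$. Its cohomology with $\bb{Z}/2$ coefficients vanishes in degrees one and two. So the oriented trivializations of its Spivak fibration form a torsor over $\pi_3^s=\bb{Z}/24$, and they are detected by the class of the collapse map. For a framing, this is the framed bordism class $[M]$.

The lifted framing of $S^3$ has class $7[M]$, because the reduced group $\pi_3^s(B\bb{Z}/7)$ is $7$-torsion. The Lie framing of $S^3$ generates $\pi_3^s$, and changing a framing by a generator of $\pi_3SO(3)$ changes its class by twice a generator. Hence every framing of $S^3$ has odd class, and the framings of $M$ realize exactly the odd classes. Choose framings of $L(7,1)$ and $L(7,2)$ with the same class. An orientation-preserving homotopy equivalence then respects the trivializations, and the Main Theorem still applies.

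\end{document}
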